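\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\e}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sD}{\mathsf{D}}

\begin{document}
\title{Blow-up for Two and Three Dimensional Keller--Segel Models with
Logarithmic Sensitivity and Sublinear Consumption of Chemoattractant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that attraction towards a signal which is only consumed can make the
cell density blow up in the physical dimensions. The model is the fully
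parabolic Keller--Segel system for traveling bands, with sensitivity $\chi/c$
and consumption rate $c^m$. Let $d\geq2$, $0<\chi<2$, and let $m<1$ be close to
$1$. In every smooth bounded domain of $\R^d$ we find smooth positive initial
data, of any prescribed mass, for which the density becomes unbounded in finite
time at exactly one prescribed point. Two-sided estimates describe the
singularity in space and time. The proof rests on a new family of backward
self-similar solutions.
\end{abstract}

\section{Introduction}
This paper concerns singularity formation in the chemotaxis-consumption system
\begin{equation}\label{sys}
\begin{cases}
n_t=\Delta n-\nabla\cdot(n\chi(c)\nabla c),\\
c_t=\Delta c-nf(c),
\end{cases}
\end{equation}
with the boundary and initial conditions
\begin{equation}\label{bc}
\frac{\partial n}{\partial\nu}\Big|_{\partial\Omega}
=\frac{\partial c}{\partial\nu}\Big|_{\partial\Omega}=0,
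\qquad n(x,0)=n_0(x),\quad c(x,0)=c_0(x).
\end{equation}
The domain $\Omega\subset\R^d$, $d\ge2$, is smooth and bounded, with outer normal
$\nu$. Bacteria of density $n$ move towards a nutrient of concentration $c$,
which they consume and do not produce. We take
\begin{equation}\label{assmp}
\chi(c)=\frac{\chi}{c},\qquad f(c)=c^m,
\end{equation}
with constants $\chi>0$ and $0\le m<1$.

System \eqref{sys} was introduced by Keller \& Segel \cite{KS} to explain
traveling bands of bacteria. They used the sensitivity in \eqref{assmp}, which
expresses the Weber--Fechner law, together with $m=0$. The whole family
\eqref{assmp} has since become a standard model for such bands, which exist when
$\chi+m>1$; see the survey \cite{Wang}. A central question about \eqref{sys} is
whether the density can blow up, as it does when the cells produce the signal;
see \cite{LW}.

For constant sensitivity and $f(c)=c$, Tao \cite{Tao} obtained global classical
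solutions for small $c_0$, and Tao \& Winkler \cite{TW} obtained eventually
smooth weak solutions for large data in three dimensional convex domains. Jiang,
Wu \& Zheng \cite{JWZ}, whose work is our starting point, asked whether a three
dimensional solution can blow up. They derived criteria, a lower bound on the
rate and a local non-degeneracy property for a hypothetical singularity. Shi,
Wang \& Yang \cite{SWY} have recently proved that for these coefficients no
singularity occurs, in any dimension. For the sensitivity $1/c$ and $f(c)=c$,
Winkler constructed global generalized solutions in the plane \cite{W16} and
radial renormalized solutions in higher dimensions \cite{W18}.

The known singular solutions of consumption models have a different character.
Wang \& Winkler \cite{WW} proved blow-up for a repulsive parabolic-elliptic system
with decaying diffusivity, and Na \cite{Na} proved loss of regularity for a
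system without diffusion. The works closest to ours concern self-similar
solutions in the whole space. Rascle \& Ziti \cite{RZ} constructed collapsing
solutions for a non-diffusing signal. Backward self-similar solutions are also
known when both components diffuse, but in higher dimensions they have infinite
mass and blow up everywhere; see the account by Jin \cite{Jin}. We know of no
earlier example of an unbounded density for \eqref{sys}--\eqref{bc} in a bounded
domain of $\R^2$ or $\R^3$, for any positive functions $\chi(c)$ and $f(c)$.

Smooth positive data generate a unique positive classical solution of
\eqref{sys}--\eqref{assmp} on a maximal interval $[0,T_{max})$, by the theory of
triangular systems \cite{Amann}. Our main result is the following.

\begin{theorem}\label{mr1}
Let $d\ge2$ and $0<\chi<2$. There is $m_0=m_0(d,\chi)\in(0,1)$ such that for each
$m\in(m_0,1)$ there is $\sigma\in(0,\frac12)$ with the following property. For
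every smooth bounded domain $\Omega\subset\R^d$ and every $x^*\in\Omega$, there
are positive $n_0,c_0\in C^\infty(\overline\Omega)$ for which the classical
solution of \eqref{sys}--\eqref{assmp} has $T_{max}<+\infty$ and satisfies
\begin{equation}\label{rate}
n(x,t)\asymp\big(T_{max}-t+|x-x^*|^2\big)^{-\sigma},\qquad
c(x,t)\asymp\big(T_{max}-t+|x-x^*|^2\big)^{\frac{1-\sigma}{1-m}}
\end{equation}
on $\overline\Omega\times[0,T_{max})$. In particular,
$\|n(t)\|_{L^\infty(\Omega)}\to+\infty$ as $t\nearrow T_{max}$, and $x^*$ is the
only blow-up point.
\end{theorem}

Here $\asymp$ means that the ratio of the two sides lies between two positive
constants. Since the problem is invariant under
$(n,c)\mapsto(\ell^{1-m}n,\ell c)$ for $\ell>0$, there is no critical mass.

\begin{corollary}
In Theorem \ref{mr1}, the mass $\int_\Omega n_0\,dx$ can be given any positive
value. Alternatively, $n_0$ and $c_0$ can be taken arbitrarily small in
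$C^k(\overline\Omega)$ for any given $k$.
\end{corollary}

For $m<1$ the signal can be exhausted in finite time, as the homogeneous solution
\begin{equation}\label{hom}
(1-m)n=1,\qquad c^{1-m}=T-t
\end{equation}
shows. The content of Theorem \ref{mr1} is therefore the unboundedness of $n$,
rather than the finiteness of $T_{max}$. The solutions in \eqref{rate} satisfy
$n\in L^1(0,T_{max};L^\infty(\Omega))$ and
$(T_{max}-t)\|n(t)\|_{L^\infty(\Omega)}\to0$. Hence the criterion, the lower
bound and the non-degeneracy property of \cite[Theorems 1.1--1.3]{JWZ} all fail
under \eqref{assmp}, even for solutions whose density does blow up.

Combining the above invariance with the parabolic scaling leads to the ansatz
\begin{equation}\label{ansatz}
(1-m)n=(T-t)^{-\sigma}N(s),\qquad c^{1-m}=(T-t)^{1-\sigma}e^{-W(s)},\qquad
s=|x|\sqrt{\frac{1-m}{\chi(T-t)}}.
\end{equation}
Scaling does not determine $\sigma$, which must be found together with the
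profile.

\begin{theorem}\label{mr2}
Let $d\ge2$ and $0<\chi<2$. There are $\theta>0$ and $m_0\in(0,1)$ such that, for
each $m\in(m_0,1)$, system \eqref{sys}, \eqref{assmp} has a smooth positive
solution of the form \eqref{ansatz} on $\R^d\times(-\infty,T)$, with
$0<\sigma\le e^{-\theta\chi/(1-m)}$ and
\begin{equation}\label{prof}
N\asymp(1+s)^{-2\sigma},\qquad e^{-W}\asymp(1+s)^{2-2\sigma},\qquad
\frac{|N'|}{N}+|W'|\le\frac{C}{1+s}.
\end{equation}
\end{theorem}

\begin{remark}
The results include the standard value $\chi=1$. They do not cover $m=1$, small
$m$ or $\chi\ge2$. The number $m_0$ is not explicit, and we make no claim of
stability.
\end{remark}

Three points of the proof deserve comment.

First, as $m\nearrow1$ the profile equations become a slow-fast system with a
cubic critical manifold, like the van der Pol equation \cite{MR}. The solution
\eqref{hom} lies on the repelling branch when $s>2$. A trajectory that leaves
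this branch falls onto a branch where $W'<0$. If it leaves near $s=2$, then $W'$
later becomes positive again; this is where $\chi<2$ and $d\ge2$ are used. If it
leaves late, then $W'$ is trapped below a negative linear function. Our profile
lies between these two behaviors. The picture is that of a canard \cite{SW}, but
the proof needs only connectedness.

Second, we must show that a positive $\sigma$ really forces the trajectory to
leave. To first order in $\sigma$ it does not, because the linearized problem has
a polynomial solution. At second order we find a resonance with coefficient
$(m-\chi)/\chi$, which excites an exponentially growing mode. It is akin to the
quadratic resonance behind the logarithmic corrections for the semilinear heat
equation \cite{FK}.

Finally, the profile is carried into a bounded domain by adjusting finitely many
unstable modes. This principle is known from other equations, see \cite{CRS,LZ}.
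In the variables $(\log n,\log c)$ it has a short proof, which we include.

Section 2 sets up the shooting problem and its singular limit. Section 3 contains
the estimates on its solutions. Theorems \ref{mr2} and \ref{mr1} are proved in
Section 4.

\section{Preliminaries}
\subsection{Notations}
We fix $d\ge2$ and $\chi\in(0,2)$, and put
\[
b=\frac1\chi>\frac12,\qquad \e=\frac{1-m}{\chi},\qquad s_+=4\sqrt b+1 .
\]
For functions of $s\geq0$ we write
\[
\dv f=f'+\frac{d-1}{s}f,\qquad \|f\|_R^2=\int_0^R|f|^2s^{d-1}ds .
\]
The parameter $\e$ is always assumed to be sufficiently small, and $o(1)$ refers
to $\e\to0$. The constants $C$ do not depend on $\e$ or on the solution, except
in Lemma \ref{far} and Sections 4.2--4.3, where one profile is fixed.

\subsection{The shooting problem}
Under \eqref{ansatz}, system \eqref{sys}, \eqref{assmp} becomes
\[
\sigma N+\frac s2N'=\dv(\e N'+NW'),\qquad
1-\sigma+\frac s2W'=\e\dv W'-b(W')^2+Ne^W .
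\]
Set $q=W'$, $U=Ne^W$ and $M=e^W\big((\frac s2-q)N-\e N'\big)$. We obtain
\begin{equation}\label{P}
\begin{cases}
\e U'=\big(\frac s2-(1-\e)q\big)U-M,\\
\e\dv q=1-\sigma+\frac s2q+bq^2-U,\\
\dv M=\big(\frac d2-\sigma\big)U+qM .
\end{cases}
\end{equation}
Conversely, $W=\int_0^sq$ and $N=Ue^{-W}$ recover the profile. In terms of
$\mu=M/U$ and $j=\frac s2-\mu$, the first and third equations read
\begin{equation}\label{Pj}
\e U'=\big(j-(1-\e)q\big)U,\qquad \e\dv j=\e\sigma+\mu(j-q),
\end{equation}
and the latter is equivalent to
\begin{equation}\label{Pmu}
\e\dv\mu=\e\Big(\frac d2-\sigma\Big)+\mu\Big(\mu+q-\frac s2\Big).
\end{equation}
We solve for $(U,q,j)$ with
\[
U(0)=\lambda,\qquad q(0)=j(0)=0,\qquad(\sigma,\lambda)\in[0,\tfrac12]\times[0,2].
\]
The contraction principle, applied to the integrated equations, gives a unique
maximal solution that depends continuously on $(\sigma,\lambda)$. The
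corresponding $N,W$ are smooth radial functions by elliptic regularity. We have
$\mu>0$ for $s>0$, and $U>0$ if $\lambda>0$. The parameter $(0,1)$ gives
$(U,q,M)=(1,0,\frac s2)$, which is \eqref{hom}.

With $q_-=\max\{-q,0\}$, consider for $s>0$ the open regions
\[
\mathcal G=\{q<0,\ j>0,\ U>1-\sigma\},\qquad
\mathcal D=\Big\{\mu>2(d+3)\Big(s+\frac1s+q_-+\sqrt U\Big)\Big\}.
\]
A solution, or its parameter, is called \emph{admissible} if it visits neither
region. An admissible solution satisfies
\begin{equation}\label{Uneg}
U\le\max\{1,2M/s\}\qquad\text{wherever } q<0 .
\end{equation}

\begin{lemma}\label{shoot}
{\rm(i)} Admissible solutions exist for all $s\ge0$.

{\rm(ii)} For an admissible solution with $\sigma>0$, no zero of $q$ in
$(0,\infty)$ is a local maximum.

{\rm(iii)} The only admissible parameter with $\sigma=0$ is $(0,1)$. For every
$\sigma_0\in(0,\frac12]$ there is a connected set
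$\mathcal C\subset[0,\sigma_0]\times(0,2)$ of admissible parameters that contains
$(0,1)$ and a point with $\sigma=\sigma_0$.
\end{lemma}

\begin{proof}
(i) Suppose that the existence interval ends at $s^*<\infty$. Where $q\ge0$ we
have $\e U'\le sU/2$. Each component of $\{q>0\}$ begins at a point where
$U\le1$. A zero of $q$ either ends such a component, or has $q'\ge0$ and hence
$U\le1$. Thus $U$ is bounded on $\{q\ge0\}$. As $\mathcal D$ is avoided, $M=\mu U$
is bounded at the zeros of $q$ in $[s^*/2,s^*)$. Where $q<0$, \eqref{Uneg} gives
$M'\le\frac d2(1+2M/s)$. Hence $U$ is bounded on $[0,s^*)$.

The equation for $q$ now bounds $q$ from below, and the avoidance of $\mathcal D$
bounds $\mu$. So $q\to+\infty$ at $s^*$. Since $\e(\log q)'-bq$ stays bounded, $q$
is not integrable there. Then \eqref{Pmu} gives $\mu\to\infty$, a contradiction.

(ii) If $q=q'=0$ at $s_0$, then $U=1-\sigma$ and $\e^2q''=-jU$ at $s_0$. At a
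local maximum we would have $j(s_0)\ge0$, with $j'(s_0)=\sigma>0$ in case of
equality. Since $q=O((s-s_0)^2)$, we get $j>0$ and $U>1-\sigma$ just after $s_0$,
and then $q<0$. The solution would enter $\mathcal G$.

(iii) We first show that no solution visits both regions. In $\mathcal G$ the
function $U$ increases. Read as linear equations, the equation for $q$ has the
negative source $1-\sigma-U$, and that for $j$ has the positive source
$\e\sigma-\mu q$. So $\mathcal G$ is forward invariant, and $\mu<s/2$ in it.

Suppose that a solution is in $\mathcal D$ at $s_0$, and let $R_0$ be the value of
$s+1/s+q_-+\sqrt U$ there. On $I=[s_0,s_0+1/R_0]$ we have $s\le2R_0$ and
$1/s\le R_0$. The inequalities
\[
\mu\ge2(d+3)R_0,\qquad U\le R_0^2,\qquad q\ge-3R_0
\]
persist on $I$. Indeed, they imply $\e\mu'\ge\mu^2/2$ and $U'\le0$, and also
$\e q'\ge(9b-4)R_0^2>0$ whenever $q=-3R_0$. Hence the solution ceases to exist
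within $I$, and $\mu>s/2$ until then.

The parameters whose solutions visit $\mathcal G$, respectively $\mathcal D$,
therefore form disjoint open sets. If $\lambda>1$, the solution enters
$\mathcal G$ at once. If $\lambda=0$, or if $\sigma=0$ and $\lambda<1$, then
$q>0$ and $U\le\lambda$ for all $s>0$; in the second case one uses that $j<0$ as
long as $q>0$. Then $\e\dv q\ge\frac s2q+bq^2$, so the solution is not global,
and by (i) it visits $\mathcal D$.

It remains to recall a standard fact of plane topology (cf.\ \cite{MS}). If two
disjoint relatively open subsets of a closed rectangle contain its top and bottom
sides respectively, then the complement of their union contains a connected set
meeting both vertical sides.
\end{proof}

\subsection{The reduced flow}
For $\e=\sigma=0$, the first two equations of \eqref{P} become $U=h(s,q)$ and
$M=G(s,q)$, where
\[
h=1+\frac s2q+bq^2,\qquad
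G=\Big(\frac s2-q\Big)h=\frac s2+q\Big(\frac{s^2}4-1+\frac{b-1}2sq-bq^2\Big).
\]
For $s>2$, the cubic $G(s,\cdot)$ has a local minimum at $\underline q(s)<0$ and a
local maximum at $\overline q(s)>0$. These \emph{folds} are the roots of
\begin{equation}\label{folds}
3q^2-(1-\chi)sq-\chi\Big(\frac{s^2}{4}-1\Big)=0 .
\end{equation}
The roots of $G=M$ with $q<\underline q$ form the \emph{lower branch}, and those
with $q>\overline q$ the \emph{upper branch}. On both, $G_q<0$. With
$\mu=\frac s2-q$, the third equation of \eqref{P} becomes the reduced equation
\begin{equation}\label{red}
G_q\,q'=M'-G_s=q\,\Gamma,\qquad \Gamma=\Big(h-\frac12\Big)\mu+\frac{d-1}{s}h .
\end{equation}

For $s_*>2$, two \emph{reduced orbits} start from $(s,M)=(s_*,s_*/2)$. The first
starts on the lower branch. The second starts on the upper branch and, on
reaching the upper fold, continues from the lower root with the same $(s,M)$.

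\begin{lemma}\label{reduced}
{\rm(i)} For each $s_*>2$, the second orbit reaches the upper fold at a finite
value of $s$, and $q\Gamma>0$ there.

{\rm(ii)} There is $\tau\in(0,1)$ such that, for $s_*=2+\tau$, both orbits reach
the lower fold at a finite value of $s$, and $q\Gamma<0$ there.
\end{lemma}

\begin{proof}
Let $q^-_*<0<q^+_*<s_*/2$ be the nonzero roots of $G(s_*,q)=s_*/2$.

(i) For $0<q<s/2$ we have $h>1$, so $\Gamma>0$. Thus $q$ decreases on the upper
branch. Since $\overline q(s)\to\infty$ as $s\to\infty$, the fold is reached at
some $\hat s$ with $\overline q(\hat s)\le q_*^+$.

(ii) Put $\omega=1+\frac s2q$. We claim that $\omega>0$ where either orbit arrives
on the lower branch, provided that $s_*$ is close to $2$. As $s_*\searrow2$,
\[
q_*^-\to\min\{0,1-\chi\}>-1,\qquad q_*^+\to\max\{0,1-\chi\}.
\]
This settles the first orbit. The roots of $G=M$ have sum $(1-\chi)s/2$, so the
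second orbit arrives at $\hat q=\frac{1-\chi}2\hat s-2\overline q(\hat s)$. If
$\chi\ge1$, then $\overline q(\hat s)\to0$, so $\hat s\to2$ by \eqref{folds} and
$\hat q\to1-\chi>-1$. If $\chi<1$, then
\[
-\hat s\hat q\le2q_*^+\hat s-\frac{1-\chi}2\hat s^2
\le\frac{2(q_*^+)^2}{1-\chi}\to2(1-\chi)<2 .
\]
The claim follows.

On the lower branch $\dv M=(\frac d{2\mu}+q)M$, so $M$ and $h=M/\mu$ stay
positive. From $G_q=(\frac s2+2bq)\mu-h$ and \eqref{red} we compute
\begin{equation}\label{omega}
\omega'=\frac{q}{2G_q}(G_q+s\Gamma),\qquad
G_q+s\Gamma=\mu(s+2bq)\,\omega+(d-2)h .
\end{equation}
As $q/G_q>0$ and $d\ge2$, the inequality $\omega>0$ persists; that is,
$-2/s<q<0$. For large $s$ this range of $q$ has $G_q>0$. Hence the fold is reached
at a finite $s$. At the fold, $\frac s2+2bq=h/\mu>0$. By \eqref{omega}, $\omega$
increases near the fold and is thus positive at it. The second identity in
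\eqref{omega} then gives $\Gamma>0$.
\end{proof}

We fix this $\tau$ and set $s_-=2+\tau$. Note that $s_-<s_+$.

\section{A priori estimates}
We write $U=1+u$, $M=\frac s2+w$ and $\bx=(u,q,w)$. Then \eqref{P} reads
\begin{equation}\label{pert}
\cL\bx=-\sigma(0,1,1)+\big(-(1-\e)uq,\ bq^2,\ qw-\sigma u\big),
\end{equation}
where
\[
\cL\bx=\Big(\e u'-\frac s2u+(1-\e)q+w,\ \ \e\dv q-\frac s2q+u,\ \
\dv w-\frac d2u-\frac s2q\Big).
\]
A $C^1$ solution of $\cL\bx=\bff$ is called \emph{regular} if $q(0)=w(0)=0$. For
continuous $\bff$ there is exactly one regular solution for each value of $u(0)$.
The polynomial
\[
\bx_1=(u_1,q_1,w_1),\qquad u_1=\frac{s^2}2-d(1+\e),\quad q_1=s,\quad
w_1=\frac s2u_1-s,
\]
satisfies $\cL\bx_1=-d(0,1,1)$. Therefore $\be=\bx-\frac\sigma d\bx_1$ satisfies,
on $[0,s_++1]$,
\begin{equation}\label{eeq}
\cL\be=\frac{\sigma^2}{d^2}\bff_*+\mathbf r,\qquad
|\mathbf r|\le C(\sigma+|\be|)|\be|,
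\end{equation}
where $\bff_*=\big(-(1-\e)u_1q_1,\ bq_1^2,\ q_1w_1-du_1\big)$.

\medskip
\textbf{First estimate.} We begin with a weighted inequality that holds across
the turning point $s=2$.

\begin{lemma}\label{energy}
Let $0<\eta<1$ and $R\le s_++1$. Let $\phi$ be Lipschitz on $[0,R]$, with
$\phi(0)=0$, $\phi'\ge\eta$ and $|s-\phi'|\le2-\eta$. For $\e$ small in terms of
$\eta$, every regular solution of $\cL\bx=\bff$ satisfies
\[
\|e^{-\phi/(2\e)}\bx\|_R^2\le C_\eta\|e^{-\phi/(2\e)}\bff\|_R^2
+C_\eta e^{-\phi(R)/\e}|u(R)q(R)| .
\]
\end{lemma}

\begin{proof}
The equations give
\[
\e\dv(uq)=s\,uq-u^2-(1-\e)q^2-wq+qf_1+uf_2,\qquad
\dv(w^2)\le w(du+sq+2f_3).
\]
Moreover,
\[
(s-\phi')uq-u^2-q^2-wq-\frac{2\phi'}{\eta^2}w^2\le-\frac\eta4|\bx|^2 .
\]
Hence $\mathcal E=\e\,e^{-\phi/\e}s^{d-1}(uq+2\eta^{-2}w^2)$ satisfies, for small
$\e$,
\[
\mathcal E'\le e^{-\phi/\e}s^{d-1}\Big(-\frac\eta8|\bx|^2+C_\eta|\bff|^2\Big).
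\]
Integration over $(0,R)$ proves the lemma.
\end{proof}

\textbf{Second estimate.} The source $\bff_*$ is resonant.

\begin{lemma}\label{reson}
For each $R\in(2,3)$ there is $\kappa_0>0$ such that, for small $\e$, every
regular solution of $\cL\bx=\bff_*$ satisfies $\|\bx\|_R\ge e^{\kappa_0/\e}$.
\end{lemma}

\begin{proof}
Write $\bff_*=(f_1,f_2,f_3)$. Eliminating $w$, we find
\[
\e\dv q=\frac s2q-u+bs^2,\qquad \dv(\e u'+q)=\frac s2u'-u+g,
\]
where $g=\dv f_1+f_2-f_3=g_0+g_1s^2+g_2s^4$ and
\[
g_0=-\e(1+\e)d^2,\qquad g_1=b+\frac d2+\e(d+1),\qquad g_2=-\frac14 .
\]
Insert $u=\sum_{k\ge0}a_ks^{2k}$ and $q=\sum_{k\ge1}p_ks^{2k-1}$. With $p_0=0$ and
$g_k=0$ for $k\ge3$, we get
\begin{equation}\label{rec}
\begin{aligned}
\e(2k+d)p_{k+1}&=\tfrac12p_k-a_k+b\,\delta_{k1},\\
(2k+d)\big(2\e(k+1)a_{k+1}+p_{k+1}\big)&=(k-1)a_k+g_k .
\end{aligned}
\end{equation}
For fixed $\e$, the quantity $k|a_k|+|p_k|$ gains a factor $O(1/k)$ at each step.
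So the series are entire, and as $a_0$ varies they give all regular solutions.

Put $\tilde a_2=a_2-\frac14$, $\tilde p_2=p_2-\frac12$, and
$(\tilde a_k,\tilde p_k)=(a_k,p_k)$ for $k\ge3$. This sequence solves the
homogeneous version of \eqref{rec} for $k\ge2$. The second equation with $k=1$
gives
\begin{equation}\label{landau}
(d+2)(4\e\tilde a_2+\tilde p_2)=b-1-\e=\frac{m-\chi}{\chi}.
\end{equation}
For small $\e$ the right-hand side has modulus at least $\e$, also when $b=1$.
Hence $Z=|\tilde a_2|+|\tilde p_2|\ge\e/C$. The other three equations with
$k\le1$ form a linear system for $(a_0,p_1,a_1)$ that is invertible at $\e=0$.
They give
\begin{equation}\label{low}
|a_0|+|a_1|+|p_1|\le C(1+Z).
\end{equation}

We now exhibit two solutions of the homogeneous recursion. Read backwards, it is
\[
a_k=\frac{2k+d}{k-1}\big(2\e(k+1)a_{k+1}+p_{k+1}\big),\qquad
p_k=2a_k+2\e(2k+d)p_{k+1},
\]
which preserves positivity. Start from positive values at index $K$, normalize by
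$p_2=1$, and let $K\to\infty$ along a subsequence. This yields a nonnegative
solution $(a_k^-,p_k^-)$ with $p_2^-=1$. It satisfies $2a_k^-\le p_k^-$, and hence
\[
p_k^-\le\frac{2(2k+d)}{k-1}(1+2\e k)\,p_{k+1}^-,\qquad a_k^-\ge2p_{k+1}^- .
\]
Therefore $a_k^-,p_k^-\ge C^{-1}k^{-d/2-1}4^{-k}e^{-\e(k+1)^2}$.

Let $(a_k^+,p_k^+)$ be the solution with $(a_2^+,p_2^+)=(1,0)$. By induction,
$a_k^+\ge0\ge p_k^+$ and
\[
\e(2k+d)|p_{k+1}^+|\ge a_k^+,\qquad 2\e(k+1)a_{k+1}^+\ge|p_{k+1}^+| .
\]
Thus $a_k^+,|p_k^+|\ge1$ for $3\le k\le1/(4\e)$.

Let $u^\pm,q^\pm$ be the corresponding series, summed over $k\ge2$. Each has terms
of one sign. Keep only the term $k=\lfloor\kappa/\e\rfloor$, with $\kappa>0$ small
in terms of $R$. We obtain $\kappa_1>0$ such that
\[
u^-,\ q^-,\ u^+,\ -q^+\ \ge\ e^{\kappa_1/\e}\qquad\text{on }[1+R/2,\,R].
\]
Write $(\tilde a_k,\tilde p_k)=\beta_-(a_k^-,p_k^-)+\beta_+(a_k^+,p_k^+)$, so that
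$|\beta_-|+|\beta_+|\ge Z/2$. If $\beta_-\beta_+\ge0$, there is no cancellation in
$\beta_-u^-+\beta_+u^+$. Otherwise there is none in $\beta_-q^-+\beta_+q^+$. With
\eqref{low}, we conclude that
\[
|u|+|q|\ge\tfrac12Ze^{\kappa_1/\e}-C(1+Z)\qquad\text{on }[1+R/2,\,R].
\]
Since $Z\ge\e/C$, the lemma holds with $\kappa_0=\kappa_1/2$.
\end{proof}

We can now fix the remaining constants. Put
\[
\theta=\frac{\tau^2}{100},\qquad\sigma_0=e^{-\theta/\e},\qquad
R_1=2+\sqrt{\frac{\theta}{d+2}}<2+\frac\tau2 ,
\]
and let $\kappa_0$ be given by Lemma \ref{reson} for $R=R_1$. Choose $\eta>0$ with
$8\eta\le\min\{\kappa_0,\theta/(d+2)\}$. Then choose $\eta_0>0$ small enough for
the absorptions in the next proof, and such that
\begin{equation}\label{eta0}
2\eta_0<\min\{|\underline q(s)|,\overline q(s)\}\qquad\text{for all }s\ge s_- .
\end{equation}
The numbers $\eta$ and $\eta_0$ depend only on $d$ and $\chi$. From now on
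$0\le\sigma\le\sigma_0$. The \emph{exit point} of an admissible solution is
\[
s_1=\inf\{s\ge0:\ |\bx(s)|>\eta_0\}\in[0,+\infty].
\]

\textbf{Third estimate.} We control the solution before its exit point, and show
that $\sigma=\sigma_0$ forces an early exit.

\begin{lemma}\label{core}
Suppose that $|\bx|\le\eta_0$ on $[0,R]$ for some $R\in[s_-,s_++1]$. Then, for
small $\e$,
\[
|\bx|<\eta_0\ \text{ on }[0,R),\qquad \sup_{[0,R]}|w|=o(1),\qquad\sigma<\sigma_0 .
\]
\end{lemma}

\begin{proof}
Set $\Sigma=\sigma_0^2e^{4\eta/\e}$. By \eqref{eeq},
$|\cL\be|\le C\eta_0|\be|+C\sigma^2$. Apply Lemma \ref{energy} to $\be$, with
$\phi'=3\eta$ on $[0,2+2\eta]$ and $\phi'=s$ beyond. The term with $\eta_0$ is
absorbed. Since $\phi(2+2\eta)\le8\eta$ and $\phi(R)-\phi(2+2\eta)\ge\tau$, we get
\begin{equation}\label{sub}
\|\be\|_{2+2\eta}\le C\big(\sigma^2e^{4\eta/\e}+e^{-\tau/(2\e)}\big)\le C\Sigma .
\end{equation}
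In particular, $|\be(s_0)|\le C\Sigma$ at some $s_0\in[2+\eta,2+2\eta]$.

Write $\be=(e_1,e_2,e_3)$ and $\varrho^2=e_1^2+e_2^2$. On $[s_0,R]$, the equations
and the inequality $s\varrho^2-4|e_1e_2|\ge(s-2)\varrho^2$ give, for small
$\eta_0$ and $\e$,
\begin{equation}\label{super}
\e(\varrho^2)'\ge\frac{s-2}2\varrho^2-C(e_3^2+\sigma^4),\qquad
|e_3'|\le C(\varrho+|e_3|+\sigma^2).
\end{equation}
For a large fixed $\Lambda$, the function $H=\varrho^2-\Lambda(e_3^2+\sigma^4)$
thus satisfies $\e H'\ge\frac{s-2}4H$. As $H(R)\le1$, we obtain $H\le X^2$, where
\[
X(s)=\exp\Big(-\frac{(R-2)^2-(s-2)^2}{16\e}\Big).
\]
Insert this into the second inequality of \eqref{super}. Gronwall's lemma and
$\int_{s_0}^sX\le C\e X(s)$ yield
\begin{equation}\label{point}
|e_3|\le C(\Sigma+\e X),\qquad\varrho\le C(\Sigma+X)\qquad\text{on }[s_0,R].
\end{equation}
On $[s_0,2+\tau/2]$ we have $X\le\sigma_0^2$. Together with \eqref{sub}, this gives
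$\|\be\|_{2+\tau/2}\le C\Sigma$.

Let $Y$ be the maximum of $|\be|$ on $[0,2+\tau/2]$. The integrated equations
bound $|e_2|/s$ and $|e_3|/s$ by $C/\e$, so $|\be'|\le C/\e$. It follows that
$Y^2(\e Y)^d\le C\Sigma^2\le C\sigma_0^3$, and hence
\begin{equation}\label{sup}
Y\le\sigma_0^{2/(d+2)} .
\end{equation}
By \eqref{point} and \eqref{sup}, $w=o(1)$ on $[0,R]$. At any point where
$|\bx|=\eta_0$, we must have $s>2+\tau/2$ and $\varrho=\eta_0+o(1)$. Then
\eqref{super} gives $(|\bx|^2)'>0$, so this point can only be $R$.

Finally, suppose that $\sigma=\sigma_0$. We use Lemma \ref{energy} on $[0,R_1]$
with $\phi'=\eta+(s-2)_+$, for which $\phi(R_1)\le\theta/(d+2)$. It shows that a
nontrivial regular solution of the homogeneous equation has $q(R_1)\ne0$. Hence
$\cL\mathbf z=\mathbf r$ has a regular solution whose second component vanishes at
$R_1$. By the same lemma, \eqref{eeq} and \eqref{sup},
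\[
\|\mathbf z\|_{R_1}\le C\sigma_0^{-1/(d+2)}\|\mathbf r\|_{R_1}\le C\Sigma .
\]
Now $d^2\sigma_0^{-2}(\be-\mathbf z)$ is a regular solution with source $\bff_*$,
and its norm is at most $Ce^{4\eta/\e}$. Since $4\eta<\kappa_0$, this contradicts
Lemma \ref{reson}.
\end{proof}

\textbf{Fourth estimate.} After the exit point, an admissible solution behaves as
if $q$ obeyed the scalar equation $\e q'=G(s,q)-M$.

\begin{lemma}\label{layer}
Let $S>s_+$, and consider admissible solutions with $s_1\in[s_-,s_+]$. For small
$\e$, the values $(U,q,M)$ on $[s_1,S]$ stay in a fixed compact subset of
$\{U>0,\ M>0\}$. For each $\delta>0$ there is $\kappa>0$ such that, for small
$\e$, on $[s_1,S]$,
\begin{align}
\pm\big(G(s,q)-M\big)\ge\delta\quad&\Longrightarrow\quad\pm\e q'\ge\kappa,\label{R1}\\
|G(s,q)-M|\le\kappa\quad&\Longrightarrow\quad|U-h(s,q)|\le\delta .\label{R2}
\end{align}
\end{lemma}

\begin{proof}
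Put $A=\frac s2-q-\frac MU$ and $B=h-U$. We claim that every limit $(s,U,q,M)$, as
$\e\to0$, of points on admissible solutions with $s,U,M>0$ in the limit satisfies
\begin{equation}\label{AB}
AB>0\qquad\text{or}\qquad A=B=0 .
\end{equation}
Center the independent variable at these points and stretch it by $1/\e$. The
solutions converge to the orbit of
\[
U_\xi=AU,\qquad q_\xi=B\qquad(s,M\text{ frozen})
\]
through the limit point. We follow this orbit forward on its maximal interval in
$\{U>0\}$. It avoids the open sets $\mathcal G$ (with $\sigma=0$) and
$\mathcal D$. Along it,
\[
A_\xi=\frac MUA-B,\qquad B_\xi=h_qB-UA ,
\]
which is a cooperative linear system for $(A,-B)$. If \eqref{AB} fails, there are
thus two cases for $\xi>0$.

In the first case, $A$ is positive and increasing, and $B<0$. Since $h\le U$, we
get $U\to\infty$. Also $q\to-\infty$, for otherwise the orbit would be global with
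$q_\xi\to-\infty$. So the orbit enters $\mathcal G$.

In the second case, $A$ is negative and decreasing, and $B>0$. Then $q$ increases
and $U\to0$; if $q$ blows up, this follows from $\int q\,d\xi=\infty$. So the
orbit enters $\mathcal D$. Both cases are impossible, and \eqref{AB} is proved.

Next we show that the solution cannot leave a region
\[
-C_3\le q\le S,\qquad C_4^{-1}\le M\le C_2,\qquad C_5^{-1}\le U\le C_1(1+M),
\]
where the large constants $C_1,\dots,C_5$ are chosen in this order. At $q=S$ we
have $A<0$, so $q'<0$ for small $\e$ by \eqref{AB}. At $U=C_1(1+M)$ we have
$q\ge0$ by \eqref{Uneg}, and $B<0$. By \eqref{AB}, $\e U'$ is then bounded above
by a negative constant, while $M'$ is bounded. Inside the region,
$M'\le C(1+M)$ with $C$ depending only on $d,S,C_1$, and this gives $C_2$. The
resulting bound on $U$ makes $q'>0$ at $q=-C_3$. Then $M'\ge-CM$ gives $C_4$, and
the avoidance of $\mathcal D$ gives $C_5$.

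Finally, $G-M=UA+(\frac s2-q)B$. So at a point satisfying \eqref{AB} with
$q<s/2$, the numbers $G-M$ and $B$ have the same sign or both vanish. If
$q\ge s/2$, both are negative. Since $\e q'=B+o(1)$, \eqref{R1} and \eqref{R2}
follow by compactness.
\end{proof}

\textbf{Fifth estimate.} We follow the excursion that begins at $s_1$. Let $s_2$
be the first point at which $q=-2\eta_0$. We say that the solution \emph{returns}
if $q>0$ somewhere after $s_2$. We say that it is \emph{trapped} if $q<0$ on
$[s_2,\infty)$ and
\begin{equation}\label{trap}
q(s)<-\frac s{4b}\qquad\text{for some }s\ge s_+ .
\end{equation}
The inequality in \eqref{trap} persists for all larger $s$. Indeed, where
$q=-s/(4b)$ and $s\ge s_+$,
\[
\e\Big(q+\frac s{4b}\Big)'=1-\sigma-\frac{s^2}{16b}-U+\frac{\e d}{4b}<0 .
\]

\begin{lemma}\label{exc}
For small $\e$, every admissible solution with $s_1\in[s_-,s_+]$ has $s_2<\infty$
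and $q'(s_2)<0$. It returns if $s_1=s_-$, and it is trapped if $s_1=s_+$.
\end{lemma}

\begin{proof}
It suffices to show that any sequence of such solutions with $\e\to0$ has a
subsequence along which the assertions hold. We may assume that $s_1\to s_*$. By
Lemma \ref{layer}, $M'$ is locally bounded, so we may also assume that $M$
converges locally uniformly to a locally Lipschitz function $M_0>0$ on
$[s_*,\infty)$. Lemma \ref{core} gives $M_0(s_*)=s_*/2$.

The values $q(s_1)$ stay away from zero. Otherwise \eqref{R2} would give
$u(s_1)\to0$ along a subsequence, contradicting $|\bx(s_1)|=\eta_0$. We may assume
that they have a fixed sign. By \eqref{eta0}, $G-M$ has the same sign at $s_1$. By
\eqref{R1}, $q$ reaches any given neighborhood of the upper root (positive sign)
or of the lower root (negative sign) within a distance $O(\e)$.

As long as this root of $G(s,\cdot)=M_0(s)$ stays away from the fold, it is
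Lipschitz in $s$, and \eqref{R1} keeps $q$ in any thin strip around it. So $q$
converges to the root, and $U-h\to0$ by \eqref{R2}. Passing to the limit in the
equation for $M$, we see that the limit is a reduced orbit.

Suppose that this orbit reaches the upper fold at $\hat s$. Fix a small
$\delta>0$, and then $\delta'>0$ small in terms of $\delta$. On
$|s-\hat s|\le\delta'$, consider the window $|q-\overline q(\hat s)|\le\delta$.
The solution is in the window at $\hat s-\delta'$, and by \eqref{R1} it cannot
leave upwards. While it is in the window, \eqref{R2} and \eqref{red} show that the
derivative of $M-G(s,\overline q(s))$ is close to the value of $q\Gamma$ at the
fold. This value is positive by Lemma \ref{reduced}. If the solution stayed in the
window, $M-G(s,q)$ would be bounded below by a positive constant on
$[\hat s+\delta'/2,\hat s+\delta']$, which contradicts \eqref{R1}.

So the solution leaves the window downwards. We have $G(\hat s,q)<M_0(\hat s)$
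between the lower root and the fold. Hence $q$ falls to any given neighborhood of
the lower root within a distance $O(\e)$, and the limit continues along the
reduced orbit.

In both cases $q$ first attains $-2\eta_0$ during the fall to the lower root. By
\eqref{eta0} and \eqref{R1}, $q'(s_2)<0$.

If $s_*=s_+$, the fall takes place where $h(s,-s/(4b))=1-s^2/(16b)<0$. Since
$G>M_0>0$ below the lower root, this root lies below $-s/(4b)$. So the solution
is trapped.

If $s_*=s_-$, Lemma \ref{reduced}(ii) says that the limit reaches the lower fold
with $q\Gamma<0$. The window argument, with signs reversed, shows that $q$ then
rises to a neighborhood of the upper root, which is positive. So the solution
returns.
\end{proof}

\textbf{Sixth estimate.} A solution that neither returns nor is trapped has the
desired behavior at infinity. Here $\e$ is fixed.

\begin{lemma}\label{far}
Suppose that an admissible solution has $\sigma>0$ and $-s/(4b)\le q<0$ for all
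large $s$. Then \eqref{prof} holds.
\end{lemma}

\begin{proof}
We consider large $s$ only. If $j>0$ at some point, then \eqref{Pj} gives $j>0$
and $\dv j\ge\sigma$ from there on. So $j$ and $U$ tend to infinity, and the
solution enters $\mathcal G$. Hence $j\le0$; that is, $U\le2M/s$. It follows that
$sM'\le(1-2\sigma)M$ and $U\le Cs^{-2\sigma}$.

The function $Q=-sq$ satisfies $0<Q\le s^2/(4b)$ and
\[
\e sQ'=s^2\Big(\frac Q2-1+\sigma\Big)-bQ^2-\e(d-2)Q+s^2U
\ge s^2\Big(\frac Q4-1\Big)-\e(d-2)Q .
\]
If $Q>8$ at a large point, then $\e Q'\ge sQ/16$ from there on, which is
impossible. So $Q\le8$, and $\tilde Q=Q-2+2\sigma$ is a bounded solution of
$\e\tilde Q'=\frac s2\tilde Q+O(s^{1-2\sigma})$. Integrating from infinity with the
factor $e^{-s^2/(4\e)}$ gives $\tilde Q=O(s^{-2\sigma})$. Thus $W'=O(1/s)$ and
$W=-(2-2\sigma)\log s+O(1)$.

Next, $J=-j\ge0$ satisfies
\[
\e J'=\Big(\frac s2+J\Big)(J+q)-\e\sigma-\e\frac{d-1}sJ .
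\]
If $J>16/s$ at a large point, then $\e J'\ge J^2/2$ from there on, contradicting
global existence. So $j=O(1/s)$, and $\e N'/N=j-q=O(1/s)$. Finally,
$P=s^{d-1}\mu N$ satisfies
\[
\frac{P'}P=\frac{d/2-\sigma}{\mu}=\frac{d-2\sigma}s+O(s^{-3}).
\]
Hence $P\asymp s^{d-2\sigma}$ and $N\asymp s^{-2\sigma}$.
\end{proof}

\section{Proof of Main Results}
\subsection{Proof of Theorem \ref{mr2}}
Choose $m_0$ so that the above lemmas hold, and $\sigma_0<\frac12$, for all
$m\in(m_0,1)$. Let $\mathcal C$ be the connected set from Lemma \ref{shoot}.
Define two disjoint subsets of $\mathcal C$ by
\begin{align*}
\mathcal C_-&=\{s_1<s_-\}\cup\{s_-\le s_1\le s_+\text{ and the solution returns}\},\\
\mathcal C_+&=\{s_1>s_+\}\cup\{s_-\le s_1\le s_+\text{ and the solution is trapped}\}.
\end{align*}
The parameter $(0,1)$ has $s_1=\infty$ and belongs to $\mathcal C_+$. By Lemma
\ref{core}, the points with $\sigma=\sigma_0$ belong to $\mathcal C_-$.

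We claim that both sets are relatively open. The function $s_1$ is upper
semicontinuous by definition. By the strict inequality in Lemma \ref{core}, it is
continuous at every point where $s_-\le s_1\le s_+$, and $\{s_1>s_+\}$ is open. At
the former points $s_2$ is also continuous, since $q'(s_2)<0$. Returning is
therefore stable under small changes of the parameter. So is being trapped,
because \eqref{trap} persists. Finally, by Lemma \ref{exc}, no point of
$\mathcal C_-$ has $s_1=s_+$, and no point of $\mathcal C_+$ has $s_1=s_-$. This
proves the claim.

Since $\mathcal C$ is connected, it contains a point outside both sets. There
$s_1\in[s_-,s_+]$, so $\sigma>0$ by Lemma \ref{shoot}(iii). The solution does not
return, so $q\le0$ on $[s_2,\infty)$, and $q<0$ there by Lemma \ref{shoot}(ii). It
is not trapped, so $q\ge-s/(4b)$ for $s\ge s_+$. Lemma \ref{far} now yields
\eqref{prof}. $\square$

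\subsection{A linear problem around the self-similar solution}
Fix a profile from Theorem \ref{mr2}. We may assume that $x^*=0$. Let $0<T<1$ and
$\rho=(T-t+|x|^2)^{1/2}$. All constants below are independent of $T$. For
$\bv=(v_1,v_2)=(\log n,\log c)$, the system reads
\begin{equation}\label{logsys}
\bv_t=\sD\Delta\bv+\mathcal F(\bv),\qquad
\sD=\begin{pmatrix}1&-\chi\\0&1\end{pmatrix},\quad
\mathcal F(\bv)=\begin{pmatrix}|\nabla v_1|^2-\chi\nabla v_1\cdot\nabla v_2\\
|\nabla v_2|^2-e^{v_1-(1-m)v_2}\end{pmatrix}.
\end{equation}
The nonzero entries of $e^{t\sD\Delta}$ are $e^{t\Delta}$ and
$-\chi t\Delta e^{t\Delta}$. Hence, both in $\R^d$ and in $\Omega$ with Neumann
conditions,
\begin{equation}\label{heat}
\|e^{t\sD\Delta}F\|_{L^\infty}+\sqrt t\,\|\nabla e^{t\sD\Delta}F\|_{L^\infty}
\le C\|F\|_{L^\infty},\qquad0<t\le1 .
\end{equation}

Let $\bv_*$ correspond to the self-similar solution. By \eqref{prof},
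\begin{equation}\label{vstar}
|\bv_*|\le C(1+|\log\rho|),\qquad|\nabla\bv_*|\le C\rho^{-1},\qquad
e^{v_{*1}-(1-m)v_{*2}}\le C\rho^{-2}.
\end{equation}
So the linearization $K$ of $\mathcal F$ at $\bv_*$ satisfies
$|K\psi|\le C\rho^{-1}(|\nabla\psi|+\rho^{-1}|\psi|)$. For
$\gamma\in(\frac12,1)$ and functions on $\R^d\times(0,T)$ or $\Omega\times(0,T)$,
put
\[
\|F\|_*=\sup\,(T-t)^{\gamma}|F|,\qquad
\|\psi\|_\sharp=\sup\,(T-t)^{\gamma-\frac12}\big(|\nabla\psi|+\rho^{-1}|\psi|\big).
\]

\begin{lemma}\label{lin}
There is $\gamma\in(\frac12,1)$ such that, for each $T\in(0,1)$, there is a linear
map $F\mapsto\psi=\mathcal SF$ for which $\psi_t=\sD\Delta\psi+K\psi+F$ in
$\R^d\times(0,T)$ in the mild sense, and
\[
\|\psi\|_\sharp\le C\|F\|_*,\qquad
\sup_{\Omega\times(0,T)}|\psi|\le CT^{\frac12-\gamma}\|F\|_* .
\]
\end{lemma}

\begin{proof}
In the variables $y=x/\sqrt{T-t}$ and $r=\log\frac T{T-t}$, the equation is
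\[
\psi_r=\sD\Delta\psi-\frac y2\cdot\nabla\psi+K_0\psi+(T-t)F,
\]
where $K_0$ is independent of $r$ and $T$. Let $E$ be the Banach space of $C^1$
functions with finite norm
$\|\psi\|_E=\sup\big(|\nabla\psi|+(1+|y|)^{-1}|\psi|\big)$. Then
$|K_0\psi|\le C(1+|y|)^{-1}\|\psi\|_E$.

Without $K_0$, the solution operator is
$S_0(r)\psi(y)=(e^{(1-e^{-r})\sD\Delta}\psi)(e^{-r/2}y)$. Differentiating this
formula gives
\[
\|S_0(r)\psi-(S_0(r)\psi)(0)\|_E\le Ce^{-r/2}\|\psi\|_E .
\]
So $S_0(1)$ has essential spectral radius at most $e^{-1/2}$. For $r\le1$, the
operator $S_0(r)$ maps $L^\infty$ to $E$ with norm at most $Cr^{-1/2}$. Duhamel's
formula therefore defines the solution operator $S(r)$ on $E$ of the equation
with $K_0$, and
\[
S(1)-S_0(1)=\int_0^1S_0(1-r)K_0S(r)\,dr .
\]
This operator sends the unit ball of $E$ to functions with
$|\psi|+|\nabla\psi|\le C(1+|y|)^{-1}$ and with $\nabla\psi$ bounded in $C^{1/2}$.
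It is compact by the Arzel\`a--Ascoli theorem. Hence the spectrum of $S(1)$ in
$\{|z|>e^{-1/2}\}$ consists of isolated eigenvalues of finite multiplicity.

Choose $\gamma\in(\frac12,1)$ so that the circle $|z|=e^{\gamma-1}$ misses the
spectrum. Let $\Pi_{in}$ and $\Pi_{out}$ be the spectral projections for its
inside and outside. At integer times the equation reads
$\psi_{k+1}=S(1)\psi_k+F_k$, where $F_k$ is the Duhamel integral over $[k,k+1]$.
We have $\|F_k\|_E\le CT^{1-\gamma}e^{(\gamma-1)k}\|F\|_*$. The sequence
\[
\psi_k=\sum_{0\le i<k}S(1)^{k-1-i}\Pi_{in}F_i-\sum_{i\ge k}S(1)^{k-1-i}\Pi_{out}F_i
\]
solves this recursion and obeys the same bound. The solution with initial value
$\psi_0$ thus satisfies $\|\psi(r)\|_E\le C(T-t)^{1-\gamma}\|F\|_*$, which is the
first estimate.

In the original variables it implies
\[
|K\psi+F|\le C(T-t)^{-\gamma}\|F\|_*,\qquad
|\psi(x,0)|\le CT^{\frac12-\gamma}(1+|x|)\|F\|_* .
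\]
The second estimate follows from Duhamel's formula for $e^{t\sD\Delta}$.
\end{proof}

\subsection{Proof of Theorem \ref{mr1}}
Take $\zeta_1,\dots,\zeta_4\in C_c^\infty(\Omega)$ with $\zeta_1=1$ near $0$ and
$\zeta_{i+1}=1$ near the support of $\zeta_i$. Put $\bv_0=\zeta_4\bv_*$. Its
residual is
\[
F_0=\partial_t\bv_0-\sD\Delta\bv_0-\mathcal F(\bv_0)
=\zeta_4\mathcal F(\bv_*)-\mathcal F(\bv_0)
-\sD\big(2\nabla\zeta_4\cdot\nabla\bv_*+\bv_*\Delta\zeta_4\big).
\]
It vanishes near $x=0$, so it is bounded by \eqref{vstar}. Thus
$\|F_0\|_*\le C_0T^\gamma$.

Let $\mathcal HF$ solve $\psi_t=\sD\Delta\psi+F$ in $\Omega$, with Neumann
conditions and zero initial value. By \eqref{heat} and $\frac12<\gamma<1$,
\[
|\mathcal HF|\le CT^{1-\gamma}\|F\|_*,\qquad
|\nabla\mathcal HF|\le C(T-t)^{\frac12-\gamma}\|F\|_* .
\]
For $F$ on $\Omega\times(0,T)$ define
\[
\Phi F=\zeta_3\,\mathcal S(\zeta_2F)+(1-\zeta_1)\,\mathcal H\big((1-\zeta_2)F\big).
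\]
This function satisfies the Neumann condition and both estimates of Lemma
\ref{lin}. Let $K_1$ be the linearization of $\mathcal F$ at $\bv_0$; it agrees
with $K$ on the support of $\zeta_3$. Since
$\zeta_3\zeta_2+(1-\zeta_1)(1-\zeta_2)=1$, we have
\[
(\partial_t-\sD\Delta-K_1)\Phi F=F+\mathcal RF .
\]
Here $\mathcal RF$ consists of the commutators with $\zeta_1$ and $\zeta_3$, and
of $-K_1$ applied to the second term of $\Phi F$. These terms involve at most one
derivative and vanish in a fixed neighborhood of $x=0$. Hence
$|\mathcal RF|\le C(T-t)^{\frac12-\gamma}\|F\|_*$, and so
\begin{equation}\label{rem}
\|\mathcal RF\|_*\le CT^{1/2}\|F\|_* .
\end{equation}

Put $\mathcal Q(\psi)=\mathcal F(\bv_0+\psi)-\mathcal F(\bv_0)-K_1\psi$. If
$|\psi|,|\tilde\psi|\le1$, then \eqref{vstar} gives
\begin{equation}\label{quad}
\|\mathcal Q(\psi)-\mathcal Q(\tilde\psi)\|_*
\le CT^{1-\gamma}\big(\|\psi\|_\sharp+\|\tilde\psi\|_\sharp\big)
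\|\psi-\tilde\psi\|_\sharp .
\end{equation}
The function $\bv=\bv_0+\Phi F$ solves \eqref{logsys} provided that
\[
F=-F_0-\mathcal RF+\mathcal Q(\Phi F).
\]
On the ball $\|F\|_*\le2C_0T^\gamma$ we have $|\Phi F|\le CT^{1/2}\le1$ for small
$T$. By \eqref{rem} and \eqref{quad}, the right-hand side is then a contraction of
this ball, and it has a fixed point.

The system is triangular, so parabolic $L^p$ and Schauder estimates can be applied
first to $v_2$ and then to $v_1$. They show that $\bv$ is smooth on
$\overline\Omega\times(0,T)$. Thus $(n,c)=(e^{v_1},e^{v_2})$ is a positive
classical solution of \eqref{sys}, \eqref{assmp} with Neumann boundary conditions.
The difference $\bv-\bv_*=\Phi F-(1-\zeta_4)\bv_*$ is bounded. So \eqref{ansatz}
and \eqref{prof} give
\[
n\asymp\rho^{-2\sigma},\qquad c^{1-m}\asymp\rho^{2-2\sigma}
\qquad\text{on }\overline\Omega\times(0,T).
\]
Taking the values at $t=T/2$ as initial data, we obtain \eqref{rate} with
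$T_{max}=T/2$. $\square$

\end{document}
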